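\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.4cm,right=3.4cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\title[Positive summation formulas on spheres]{Positive summation formulas on spheres and the optimality of even unimodular lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a Poisson-type summation formula on $\R^d$ with nonnegative weights, such as the one relating the pair correlations of a point configuration to its diffraction. For $d\geq 8$, we bound how unevenly the weights can be distributed over the spheres centered at the origin. Every even unimodular lattice attains our bounds, which are therefore sharp in all dimensions divisible by $8$. In particular, among all periodic configurations of density one, these lattices have the most repeated distances and the largest mean square error in the sphere problem, on logarithmic average. Both facts follow from a universal optimality theorem for the power spectrum of the squared distances. The proof uses a new linear program, whose optimal auxiliary functions we construct as Poincar\'e-type series.
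\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
We show that the spheres of radius $\sqrt{2n}$, weighted as in an even unimodular lattice, solve a family of extremal problems in every dimension in which such lattices exist.

A \emph{positive pair} on $\R^d$ is a pair $(\mu,\nu)$ of nonnegative tempered measures such that
\[
\int \hat f\,d\mu=\int f\,d\nu\quad\text{for all Schwartz functions } f,\qquad \mu(\{0\})=\nu(\{0\})=1 .
\]
The counting measures of a lattice of covolume one and of its dual form a positive pair. More generally, $\mu$ may describe the average view from a point of a periodic configuration of density one. The same holds for a stationary, ergodic, simple point process of intensity one with locally finite second moments. In these cases $\nu$ is the diffraction measure, see \cite[\S2]{CCV}. Let $B_r$ be the closed ball of radius $r$ about the origin, let $\omega$ be the area of the unit sphere, and put
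\[
m(r)=\mu(\{|x|=r\}),\qquad \Delta(r)=\mu(B_r)-\vol(B_r).
\]

\begin{theorem}\label{thm:concrete}
Let $d\geq8$ and let $(\mu,\nu)$ be a positive pair on $\R^d$. Then
\begin{equation}\label{eq:energy}
\limsup_{R\to\infty}\frac1{\log R}\sum_{1\leq r\leq R}\Big(\frac{m(r)}{\omega r^{d-1}}\Big)^2\leq\frac{\zeta(d-1)}{\zeta(d)} .
\end{equation}
If $\nu(B_r\setminus\{0\})=o(r^2)$ as $r\to0$, as is the case for every periodic configuration, then also
\begin{equation}\label{eq:variance}
\limsup_{R\to\infty}\frac1{\log R}\int_1^R\Big(\frac{\Delta(r)}{\omega r^{d-2}}\Big)^2\frac{dr}r\leq\frac{\zeta(d-2)}{12\,\zeta(d)} .
\end{equation}
For every even unimodular lattice both limits exist and both bounds are attained.
\end{theorem}

The sum in \eqref{eq:energy} runs over all real $r$ with $m(r)>0$ and is a weighted count of pairs of equal distances. To state the result behind both bounds, define for $z=\tau+iy$ in the upper half plane $\H$ and for $0<\eps<1$
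\begin{equation}\label{eq:def-S}
\theta_\mu(z)=\int e^{\pi iz|x|^2}d\mu(x),\qquad
dS^\mu_\eps(\tau)=\frac{\gamma_d}{\log(1/\eps)}\Big(\int_\eps^1|\theta_\mu(\tau+iy)|^2y^{d-2}dy\Big)d\tau ,
\end{equation}
where $\gamma_d^{-1}=\int_\R(1+t^2)^{-d/2}dt$. A \emph{spectrum} of $\mu$ is a vague limit of the measures $S^\mu_\eps$ along a sequence $\eps\to0$. It is the power spectrum of the numbers $|x|^2/2$, averaged over all scales. We will see that spectra always exist. The extremal one is the measure
\[
S_d=\sum_{a/b\in\Q}b^{-d}\,\delta_{a/b}\qquad(b\geq1,\ \gcd(a,b)=1).
\]

\begin{theorem}\label{thm:universal}
Let $d\geq8$, let $(\mu,\nu)$ be a positive pair on $\R^d$ and let $S$ be a spectrum of $\mu$. Then for every $\alpha>0$,
\begin{equation}\label{eq:universal}
\int_{\tau\neq0}\frac{dS(\tau)}{(1+\alpha|\tau|)^d}\leq\int_{\tau\neq0}\frac{dS_d(\tau)}{(1+\alpha|\tau|)^d}=2\sum_{\substack{j,b\geq1\\ \gcd(j,b)=1}}\frac1{(\alpha j+b)^d}.
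\end{equation}
Equality for a single $\alpha$ forces $S=S_d$. The only spectrum of an even unimodular lattice is $S_d$.
\end{theorem}

Thus one measure is optimal for all positive mixtures of the functions $(1+\alpha|\tau|)^{-d}$ at once. For example, integration against $\alpha^{p-1}d\alpha$ gives
\begin{equation}\label{eq:riesz}
\int_{\tau\neq0}|\tau|^{-p}\,dS(\tau)\leq\frac{2\zeta(p)\zeta(d-p)}{\zeta(d)},\qquad 1<p<d-1 .
\end{equation}
No lattice other than the even unimodular ones attains equality in \eqref{eq:universal}, see Proposition \ref{prop:lattices}. Theorem \ref{thm:concrete} also limits the number of spheres from which a positive summation formula can be built.

\begin{corollary}\label{cor:spheres}
Let $d\geq8$ and let $(\mu,\nu)$ be a positive pair on $\R^d$. If $N(R)\leq\infty$ is the number of spheres $\{|x|=r\}$ with $r\leq R$ that meet the support of $\mu$, then
\begin{equation}\label{eq:count}
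\limsup_{R\to\infty}\frac{N(R)}{R^2/2}\geq\frac{\zeta(d)}{\zeta(d-1)} .
\end{equation}
\end{corollary}

The right hand side exceeds $0.995$, and the left hand side equals $1$ for even unimodular lattices. In \S\ref{sec:complements} we deduce the same lower bound for the number of root radii of any optimal radial function in the Cohn--Elkies bound.

\subsection{Context}
The interpolation formula of Radchenko and Viazovska \cite{RV}, and its extension by Stoller \cite{Stoller} to spheres in all dimensions, single out radii whose squares form an arithmetic progression. These formulas grew out of the linear programming bounds for sphere packing and energy \cite{CE,CK}. Such bounds use nothing about a configuration except that it gives rise to a positive pair, and they are sharp when a lattice is extremal among all positive pairs. This happens for $E_8$ and the Leech lattice \cite{Viazovska,CKMRV17,CKMRV22}, which were recently shown to be optimal for stealthiness as well \cite{CCV}, and for the hexagonal lattice \cite{OAI-triangular}. All known sharp cases of these bounds lie in dimensions $1$, $2$, $8$ and $24$, although the interpolation formulas exist in every dimension.

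It is natural to ask whether the radii $\sqrt{2n}$ keep an extremal role in higher dimensions. Theorem \ref{thm:universal} shows that they do, against the same class of competitors. Our functionals are quadratic in $\mu$ and depend only on its behavior at large distances. They do not distinguish between even unimodular lattices of the same dimension, and we make no claim about packing densities. We also do not determine the optimal constants when $8\nmid d$, and our final positivity estimate does not cover $d<8$.

For individual lattices the quantities in Theorem \ref{thm:concrete} are classical. For an integral lattice, the left side of \eqref{eq:energy} is a Rankin--Selberg residue \cite{Rankin}. For $d\geq5$, the bound $\Delta(r)=O(r^{d-2})$ is due to Landau \cite{Landau} for rational lattices and to G\"otze \cite{Gotze} for all lattices, with constants depending on the lattice. Conway and Sloane \cite{CS} studied which lattices of given covolume have the fewest distances. For arbitrary finite sets, the order of magnitude in Erd\H os's distinct distances problem is the subject of \cite{GK,TYZ,OAI-Erdos}. Theorem \ref{thm:concrete} concerns infinite configurations of fixed density, for which it gives the best constant in the count of repeated distances.

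\subsection{Ideas}
\subsubsection{A linear program for spectra}
In \S\ref{sec:harmonic} we show that spectra $S$ and $\tilde S$ of $\mu$ and $\nu$ are positive and positive definite measures on $\R$ with a unit atom at the origin. Away from the origin they are exchanged by $\tau\mapsto1/\tau$, with weight $|\tau|^{-d}$. The inversion changes the scale, which is why we average logarithmically. These constraints are linear in $(S,\tilde S)$, so a quadratic problem on $\R^d$ becomes a linear program on the line.

Several ingredients of this step have precedents. The $L^2$ duality between distances and spherical averages of the Fourier transform goes back to Mattila \cite{Mattila}. Bounding multiplicities by a positive test function is the method of Montgomery \cite{Mon73}. The a priori estimate in Lemma \ref{lem:apriori} plays the role, for general positive pairs, of the upper bounds of Eskin, Margulis and Mozes \cite{EMM} for lattices.

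\subsubsection{Solving the program by Poincar\'e-type series}
The optimal auxiliary functions are supplied by the next theorem, which is proved in \S\ref{sec:poincare}. Write
\[
Dg(\tau)=2g(\tau)-g(\tau+1)-g(\tau-1),\qquad\text{so that}\quad\widehat{Dg}(\xi)=4\sin^2(\pi\xi)\,\hat g(\xi).
\]

\begin{theorem}\label{thm:auxiliary}
Let $d\geq8$ and $\alpha>0$. There are even continuous functions $g_1,g_2:\R\to\R$ of size $O((1+|\tau|)^{-2})$, with strictly positive Fourier transforms, such that $h_i=Dg_i$ satisfy
\begin{gather}
(1+\alpha|\tau|)^{-d}+h_1(\tau)+|\tau|^{-d}h_2(1/\tau)=0\qquad(\tau\neq0),\label{eq:functional}\\
h_1(0)+h_2(0)=2\sum_{\substack{j,b\geq1\\ \gcd(j,b)=1}}(\alpha j+b)^{-d}.\label{eq:value}
\end{gather}
\end{theorem}

The factor $\sin^2$ is taken from Viazovska's work \cite{Viazovska}, and \eqref{eq:functional} is an analogue on the real line of the functional equations in \cite{CKMRV22}. As in \cite{Stoller}, we solve it by summing the inhomogeneous term over a set of words. Here the words are the unimodular matrices with nonnegative entries, and they carry recursively defined integer weights. The resulting series resemble the period functions of Lewis and Zagier \cite{LZ}. Their Fourier transforms are explicit, and their positivity can be checked by hand.

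\subsection{Notation and preliminary facts}
We normalize $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. If $(\mu,\nu)$ is a positive pair, then both measures are even and $(\nu,\mu)$ is a positive pair as well. Applying the summation formula to Gaussians gives
\begin{equation}\label{eq:theta}
\theta_\mu(z)=(z/i)^{-d/2}\,\theta_\nu(-1/z).
\end{equation}
We write $z=\tau+iy$ and $w=-1/z=u+iv$ throughout, so that $v=y|w|^2$. We have $|\theta_\nu(w)-1|\leq\theta_\nu(iv)-1$, which tends to $0$ as $v\to\infty$. Hence $\theta_\mu(iy)\sim y^{-d/2}$ as $y\to0$, and Karamata's Tauberian theorem gives
\begin{equation}\label{eq:density}
\mu(B_r)\sim\vol(B_r)=\omega r^d/d\qquad(r\to\infty).
\end{equation}
Implied constants may depend on $d$, on the pair $(\mu,\nu)$ and on $\alpha$.

\section{Harmonic analysis of spectra}\label{sec:harmonic}
In this section $(\mu,\nu)$ is a positive pair and it is enough that $d\geq4$. Define a measure on $\H$ by $dM_\mu=|\theta_\mu(z)|^2y^{d-2}\,d\tau\,dy$. By \eqref{eq:theta}, for $F\geq0$,
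\begin{equation}\label{eq:covariance}
\int_\H F(z)\,dM_\mu(z)=\int_\H F(-1/w)\,|w|^{-d}\,dM_\nu(w).
\end{equation}
For $h\in L^1(\R)$, Fubini's theorem gives
\begin{equation}\label{eq:pairs}
\int_\R h(\tau)|\theta_\mu(\tau+iy)|^2d\tau=\iint\hat h\Big(\frac{|x'|^2-|x|^2}2\Big)e^{-\pi y(|x|^2+|x'|^2)}d\mu(x)\,d\mu(x').
\end{equation}
The function $h(\tau)=\max(1-|\tau|/\delta,0)$ has $\hat h\geq0$, and translating $h$ multiplies $\hat h$ by a function of modulus one. This gives Wiener's inequality (see \cite[Ch.~7]{Mon94})
\begin{equation}\label{eq:wiener}
\int_{|\tau-\tau_0|\leq\delta/2}|\theta_\mu(\tau+iy)|^2d\tau\leq2\int_{|\tau|\leq\delta}|\theta_\mu(\tau+iy)|^2d\tau\qquad(\tau_0\in\R).
\end{equation}
It is our substitute for the periodicity of a modular form.

\begin{lemma}\label{lem:apriori}
We have $M_\mu(I\times[\eta,2\eta])\ll1$, uniformly over intervals $I$ of length one and $0<\eta\leq1$.
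\end{lemma}
\begin{proof}
Fix $\eps\in(0,1)$. Let $K$ be the supremum of the $M_\mu$- and $M_\nu$-measures of all such boxes with $\eps\leq\eta\leq1$. It is finite, since the theta functions are bounded for $y\geq\eps$. Let $0<\delta\leq1/10$. Boxes with $\eta\geq\delta$ have measure $O_\delta(1)$. For $\eps\leq\eta<\delta$, inequality \eqref{eq:wiener} gives
\[
M_\mu(I\times[\eta,2\eta])\leq4\delta^{-1}M_\mu(\Omega),\qquad\Omega=[-\delta,\delta]\times[\eta,2\eta].
\]
On the part of $\Omega$ where $v\geq1$ we have $|\theta_\mu(z)|^2\leq\theta_\nu(i)^2|z|^{-d}$, so this part has measure $O(1)$. On the remaining part,
\[
|u|\geq\frac1{4\delta},\qquad v<1,\qquad\eta u^2\leq v\leq4\eta u^2 .
\]
The points $w$ of this region with $n\leq|u|\leq n+1$ are covered by eight of the boxes in the definition of $K$. By \eqref{eq:covariance},
\[
M_\mu(\Omega)\leq O(1)+8K\sum_{n\geq1/(4\delta)-1}n^{-d}\leq O(1)+C\delta^{d-1}K,
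\]
where $C$ depends only on $d$. The same holds for $\nu$, so $K\leq4C\delta^{d-2}K+O_\delta(1)$. Choosing $\delta$ small gives a bound for $K$ that is independent of $\eps$.
\end{proof}

Next we isolate the main term near $z=0$. Put
\[
\theta_\mu^0(z)=\theta_\mu(z)-(z/i)^{-d/2}=(z/i)^{-d/2}\big(\theta_\nu(w)-1\big).
\]

\begin{lemma}\label{lem:origin}
Let $q=0$, or let $q=2$ and assume $\nu(B_r\setminus\{0\})=o(r^2)$ as $r\to0$. Then
\[
\lim_{\delta\to0}\,\limsup_{\eps\to0}\frac1{\log(1/\eps)}\int_\eps^1\int_{-\delta}^\delta|\theta^0_\mu(z)|^2|z|^{-q}y^{d-2}\,d\tau\,dy=0 .
\]
\end{lemma}
\begin{proof}
Let $\delta\leq1/4$. The range $y\geq\delta$ contributes $O_\delta(1)$ to the integral. In the variable $w$, the rest is at most
\[
\iint_{|w|\geq1/(2\delta),\ \eps\leq v\leq1/\eps}|\theta_\nu(w)-1|^2|w|^{q-d}v^{d-2}\,du\,dv .
\]
Where $v\leq1$ we have $|u|\geq1/(4\delta)$, so by Lemma \ref{lem:apriori} this part is $O(\delta^{d-1-q}\log(1/\eps))$. The part $v\geq1$ is
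\[
\ll\int_1^{1/\eps}\big(\theta_\nu(iv)-1\big)^2v^{q-1}dv=o(\log(1/\eps)).
\]
Indeed, $\theta_\nu(iv)-1=\int_0^\infty\nu(B_r\setminus\{0\})\,2\pi vr\,e^{-\pi vr^2}dr$ is $o(v^{-q/2})$ in both cases.
\end{proof}

\begin{proposition}\label{prop:spectra}
Every sequence $\eps\to0$ has a subsequence along which $S^\mu_\eps$ and $S^\nu_\eps$ converge vaguely. The limits $S$ and $\tilde S$ have the following properties, also with their roles exchanged.
\begin{enumerate}[(i)]
\item The measure $S$ is even, and its mass on intervals of length one is bounded.
\item If $h$ is continuous and $O((1+|\tau|)^{-2})$, then $\int h\,dS_\eps^\mu\to\int h\,dS$ along the subsequence. If also $\hat h\geq0$, then $\int h\,dS\geq0$.
\item $S(\{0\})=1$.
\item For Borel functions $f\geq0$, we have $\int_{\tau\neq0}f(\tau)\,dS(\tau)=\int_{\tau\neq0}f(1/\tau)|\tau|^{-d}\,d\tilde S(\tau)$.
\end{enumerate}
\end{proposition}
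\begin{proof}
The measures $S^\mu_\eps$ are even. By Lemma \ref{lem:apriori}, their mass on intervals of length one is bounded uniformly for $\eps\leq1/2$. This gives the subsequence, (i), and the first claim of (ii). The second claim follows from \eqref{eq:pairs}.

For (iii), observe that $\gamma_d\int_\eps^1\int_{-\delta}^\delta|z|^{-d}y^{d-2}\,d\tau\,dy=\log(1/\eps)+O_\delta(1)$. By Lemma \ref{lem:origin} with $q=0$ and the triangle inequality in $L^2$, we get $S([-\delta,\delta])\to1$ as $\delta\to0$.

For (iv), we may take $f$ continuous with compact support in $\R\setminus\{0\}$. Apply \eqref{eq:covariance} to $F(z)=f(\tau)\mathbf 1_{[\eps,\eta]}(y)$ with $\eta$ small and fixed. On the support of $F$, the variable $u$ stays in a compact subset of $\R\setminus\{0\}$, and $v\asymp y$. By Lemma \ref{lem:apriori}, replacing the condition $\eps\leq y\leq\eta$ by $\eps\leq v\leq\eta$ over this compact set changes the integral by $O(1)$. Moreover $f(-u/|w|^2)|w|^{-d}$ tends uniformly to $f(-1/u)|u|^{-d}$ there as $v\to0$. Divide by $\log(1/\eps)$, let $\eps\to0$ and then $\eta\to0$, and use that $\tilde S$ is even.
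\end{proof}

\section{Proof of the main theorems}\label{sec:proof}
Here we deduce Theorems \ref{thm:concrete} and \ref{thm:universal} from Theorem \ref{thm:auxiliary}.

\subsection{Proof of Theorem \ref{thm:universal}}
After passing to a subsequence, $S$ belongs to a pair $(S,\tilde S)$ as in Proposition \ref{prop:spectra}. Integrate \eqref{eq:functional} against $S$ over $\R\setminus\{0\}$. By (iii) and (iv),
\begin{equation}\label{eq:deficit}
\int_{\tau\neq0}(1+\alpha|\tau|)^{-d}dS(\tau)=h_1(0)+h_2(0)-\int_\R h_1\,dS-\int_\R h_2\,d\tilde S .
\end{equation}
The last two integrals are nonnegative by (ii), so \eqref{eq:universal} follows from \eqref{eq:value}.

Suppose that $S$ and $\tilde S$ have period $1$. We claim that both give mass $b^{-d}$ to each reduced fraction $a/b$. For $b=1$ this follows from (iii). For $b>1$ we may assume $0<a<b$, and then $S(\{a/b\})=(b/a)^{-d}\tilde S(\{b/a\})=b^{-d}$ by (iv) and induction on $b$. Thus $S\geq S_d$, and \eqref{eq:universal} forces $S=S_d$. For an even unimodular lattice, $\theta_\mu=\theta_\nu$ has period $1$, so $S_d$ is the only spectrum.

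Finally, suppose that equality holds in \eqref{eq:universal} for some $\alpha$. Then $\int Dg_1\,dS=0$ by \eqref{eq:deficit}. Let $\varphi$ be a real even Schwartz function such that $\hat\varphi$ has compact support. Since $\hat g_1$ is continuous and strictly positive, $g_1\pm\eta\varphi$ has positive Fourier transform for small $\eta$. So (ii) gives $\int D\varphi\,dS=0$. As $S$ is even and tempered, it follows that $DS=0$. For each bounded Borel set $E$, the function $n\mapsto S(E+n)$ on $\Z$ is therefore affine and nonnegative, hence constant. The same applies to $\tilde S$. Both measures have period $1$, and so $S=S_d$.\qed

\subsection{Proof of Theorem \ref{thm:concrete}}
The duplication formula gives $\gamma_d\Gamma(d-1)(2\pi)^{1-d}=2\omega^{-2}$. Consequently
\[
W_\eps(r):=\gamma_d\int_\eps^1y^{d-2}e^{-2\pi yr^2}dy=\frac{2}{\omega^2r^{2d-2}}\cdot\frac1{\Gamma(d-1)}\int_{2\pi\eps r^2}^{2\pi r^2}t^{d-2}e^{-t}dt .
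\]
For a nonnegative measure $\varrho$ on $[0,\infty)$ of polynomial growth, put
\[
\mathcal A_\eps(\varrho)=\frac1{\log(1/\eps)}\int W_\eps\,d\varrho,\qquad
\mathcal B_R(\varrho)=\frac1{\log R}\int_{[1,R]}\frac{d\varrho(r)}{\omega^2r^{2d-2}} .
\]
Then
\begin{equation}\label{eq:tauber}
\liminf_{\eps\to0}\mathcal A_\eps\leq\liminf_{R\to\infty}\mathcal B_R\leq\limsup_{R\to\infty}\mathcal B_R\leq\limsup_{\eps\to0}\mathcal A_\eps .
\end{equation}
For the last inequality take $\eps=(TR)^{-2}$ with $T$ large and fixed, so that the second factor of $W_\eps(r)$ is close to $1$ for $T\leq r\leq R$. For the first take $\eps=R^{-2+\eta}$ with $\eta>0$ small. That factor is always at most $1$, and the range $r>R$ then contributes $o(1)$.

To prove \eqref{eq:energy}, let $\varrho=\sum_rm(r)^2\delta_r$ and $h(\tau)=\frac12\alpha(d-1)(1+\alpha|\tau|)^{-d}$. We have $\hat h(0)=1$. Also $\hat h\geq0$ by P\'olya's criterion, since $h$ is even, and convex and decreasing on $(0,\infty)$. Keeping only the pairs with $|x|=|x'|$ in \eqref{eq:pairs}, we get $\mathcal A_\eps(\varrho)\leq\int h\,dS^\mu_\eps$. By Proposition \ref{prop:spectra} and Theorem \ref{thm:universal},
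\[
\limsup_{\eps\to0}\mathcal A_\eps(\varrho)\leq\int_\R h\,dS_d .
\]
As $\alpha\to0$, the right hand side tends to the mass of $S_d$ per period. This mass is $\sum_b\phi(b)b^{-d}=\zeta(d-1)/\zeta(d)$, where $\phi$ is Euler's function, so \eqref{eq:energy} follows from \eqref{eq:tauber}.

For an even unimodular lattice, take instead $h(\tau)=\max(1-|\tau|,0)$. Its Fourier transform vanishes at the nonzero integers, so
\[
\mathcal A_\eps(\varrho)=\int h\,dS^\mu_\eps\longrightarrow\int h\,dS_d=\frac{\zeta(d-1)}{\zeta(d)} .
\]

To prove \eqref{eq:variance}, let $d\varrho=\Delta(r)^2r\,dr$. Integration by parts gives
\[
\theta^0_\mu(z)=-2\pi iz\int_0^\infty\Delta(r)e^{\pi izr^2}r\,dr .
\]
By Plancherel's theorem in the variable $r^2/2$,
\[
\mathcal A_\eps(\varrho)=\frac{\gamma_d}{\log(1/\eps)}\int_\eps^1\int_\R\frac{|\theta^0_\mu(z)|^2}{4\pi^2|z|^2}\,y^{d-2}\,d\tau\,dy .
\]
In the range $|\tau|\geq\delta$, Lemma \ref{lem:apriori} and the Cauchy--Schwarz inequality allow us to replace $\theta_\mu^0$ by $\theta_\mu$ and $|z|$ by $|\tau|$, with an error $o(1)$. The range $|\tau|<\delta$ is negligible as $\delta\to0$, by Lemma \ref{lem:origin} with $q=2$. Hence, along any sequence with $S^\mu_\eps\to S$,
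\begin{equation}\label{eq:variance-limit}
\mathcal A_\eps(\varrho)\longrightarrow\int_{\tau\neq0}\frac{dS(\tau)}{4\pi^2\tau^2}.
\end{equation}
By \eqref{eq:riesz} with $p=2$, this is at most $\zeta(d-2)/(12\zeta(d))$, with equality when $S=S_d$. We conclude by \eqref{eq:tauber}.\qed

\subsection{Proof of Corollary \ref{cor:spheres}}
Let $\ell$ be the left side of \eqref{eq:count}, which we may assume finite. Summing over the radii $1\leq r\leq R$ that occur in the support of $\mu$, we have
\[
\Big(\sum_r\frac{m(r)}{\omega r^d}\Big)^2\leq\sum_r\Big(\frac{m(r)}{\omega r^{d-1}}\Big)^2\cdot\sum_r\frac1{r^2}.
\]
By \eqref{eq:density} and partial summation, the sum on the left is $(1+o(1))\log R$. The last sum is at most $(\ell+o(1))\log R$. Now apply \eqref{eq:energy}.\qed

\section{Construction by Poincar\'e-type series}\label{sec:poincare}
This section contains the proof of Theorem \ref{thm:auxiliary}. If $(g_1,g_2)$ has the required properties for $\alpha$, then the substitution $\tau\mapsto1/\tau$ shows that $(\alpha^dg_2,\alpha^dg_1)$ has them for $1/\alpha$. We therefore assume from now on that $0<\alpha\leq1$.

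\subsection{Weights on nonnegative unimodular matrices}
Let $\mathcal P$ be the set of ordered pairs $(A,B)$ of vectors in $\N_0^2$ with $\det(A,B)=A_1B_2-A_2B_1=\pm1$. Call $(e_1,e_2)$ and $(e_2,e_1)$ the \emph{roots}. By the Euclidean algorithm, every other element of $\mathcal P$ can be written in exactly one way as $(A,A+B)$ or $(A+B,B)$ with $(A,B)\in\mathcal P$. We may thus define $c^+:\mathcal P\to\Z$ to be zero on the roots and to satisfy
\begin{equation}\label{eq:recursion}
c^+(A+B,B)=-c^+(A,B),\qquad c^+(A,A+B)=1+c^+(A,B)+c^+(B,A).
\end{equation}
We also put $c^-(A,B)=\det(A,B)B_1B_2$. Induction shows that
\begin{equation}\label{eq:c-bound}
|c^+(A,B)|\leq B_1+B_2-1 .
\end{equation}
In particular, both weights vanish when $B$ is $e_1$ or $e_2$.

\begin{lemma}\label{lem:weights}
Let $\sigma=\pm1$ and $c=c^\sigma$. Then $c(e_1,e_1+e_2)=1$, and for all $(A,B)\in\mathcal P$,
\begin{gather}
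c(A+B,B)=-\sigma c(A,B),\label{eq:R1}\\
c(A,A+B)=\sigma c(B,A+B),\label{eq:R2}\\
c(A,2A+B)-2c(A,A+B)+c(A,B)=2\sigma c(A+B,A).\label{eq:R3}
\end{gather}
\end{lemma}
\begin{proof}
All claims except \eqref{eq:R3} are immediate from the definitions. For $\sigma=-1$, both sides of \eqref{eq:R3} equal $2\det(A,B)A_1A_2$. For $\sigma=1$, take the difference of the identities
\begin{align*}
c(A,2A+B)-c(A,A+B)&=1+c(A+B,A),\\
c(A,A+B)-c(A,B)&=1+c(B,A)=1-c(A+B,A).\qedhere
\end{align*}
\end{proof}

Let $B=(j,b)$ with coprime $j,b\geq1$. There is a unique decomposition $B=L+L'$ with $(L,L')\in\mathcal P$ and $\det(L,B)=1$. Write $L=(l,a)$, so that
\begin{equation}\label{eq:def-a}
lb-aj=1,\qquad 0\leq a<b .
\end{equation}
For fixed $b$, the number $a$ depends only on $j$ modulo $b$. The vectors $A$ with $(A,B)\in\mathcal P$ are $L+nB$ and $L'+nB$ with $n\geq0$. Set $\kappa^\sigma(B)=c^\sigma(L,B)$, so that $\kappa^-(j,b)=jb$. By \eqref{eq:R1} and \eqref{eq:R2},
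\begin{equation}\label{eq:progressions}
c^\sigma(L+nB,B)=(-\sigma)^n\kappa^\sigma(B),\qquad c^\sigma(L'+nB,B)=\sigma(-\sigma)^n\kappa^\sigma(B).
\end{equation}
Define $\psi(a,b)=(-1)^a$ for odd $b$ and $\psi(a,b)=0$ for even $b$.

\begin{lemma}\label{lem:kappa}
We have $\kappa^+(j,1)=j$. For $b\geq2$ and $a$ as in \eqref{eq:def-a},
\[
\kappa^+(j,b)=Z(j,b)+\psi(a,b)\,j/b,
\]
where $Z(j,b)$ has period $b$ in $j$ and $|Z(j,b)|\leq2b$. If $2\leq b\leq6$, then $Z(j,b)>0$.
\end{lemma}
\begin{proof}
Write $A^\sharp=(A_1+A_2,A_2)$. We claim that on $\mathcal P$,
\[
c^+(A^\sharp,B^\sharp)-c^+(A,B)=\det(A,B)\,\psi(A_2,B_2).
\]
Both sides equal $1$ at $(e_1,e_2)$ and $0$ at $(e_2,e_1)$. Both satisfy the recursion \eqref{eq:recursion} with the term $1$ removed. For the right hand side, this amounts to the identities $\psi(a+b,b)=-\psi(a,b)$ and $\psi(a,a+b)=\psi(a,b)-\psi(b,a)$, which hold whenever $a$ and $b$ are not both even. This proves the claim, and hence $\kappa^+(j+b,b)=\kappa^+(j,b)+\psi(a,b)$.

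As $\kappa^+(1,1)=1$, we obtain the formula for $b=1$. We also obtain the periodicity of $Z$, and \eqref{eq:c-bound} with $j<b$ gives $|Z|\leq2b$. Finally, \eqref{eq:recursion} yields $\kappa^+(1,b)=b$ and
\[
\begin{array}{c|cccccc}
(j,b)&(2,3)&(3,4)&(2,5)&(3,5)&(4,5)&(5,6)\\ \hline
\kappa^+(j,b)&2&4&2&1&4&6
\end{array}
\]
So $\kappa^+(j,b)\geq1>j/b$ for all coprime $1\leq j<b\leq6$.
\end{proof}

\subsection{The series and its functional equation}
Put $\lambda(A)=\alpha A_1+A_2$. For $\sigma=\pm1$ and real $s,t>0$, define
\[
F^\sigma(s,t)=\sum_{(A,B)\in\mathcal P}\frac{c^\sigma(A,B)}{(\lambda(A)s+\lambda(B)t)^d}.
\]
For fixed $B$, the absolute values of the terms add up to $O_{s,t}(|B|^{2-d})$, so the series converges absolutely.

\begin{proposition}\label{prop:six-term}
Let $F=F^\sigma$. For distinct $s,t>0$,
\begin{multline}\label{eq:six-term}
F(s+t,t)-2F(s,t)+F(|s-t|,t)\\
+\sigma\big(F(s+t,s)-2F(t,s)+F(|s-t|,s)\big)=(\alpha s+t)^{-d}+\sigma(s+\alpha t)^{-d}.
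\end{multline}
\end{proposition}
\begin{proof}
Exchanging $s$ and $t$ multiplies both sides by $\sigma$, so assume $s>t$. Abbreviate $c=c^\sigma$ and $[A,B]=(\lambda(A)s+\lambda(B)t)^{-d}$. We have $F(s-t,t)=\sum c(A,B)[A,B-A]$. The roots contribute nothing to this sum. Writing its other indices as $(A,A+B)$ or $(A+B,B)$, we get
\[
F(s-t,t)=\sum_{\mathcal P}c(A,A+B)[A,B]+\sum_{\mathcal P}c(A+B,B)[A+B,-A].
\]
By \eqref{eq:R1}, the last sum cancels $\sigma F(s-t,s)$. Moreover,
\[
F(s+t,t)=\sum_{\mathcal P}c(A,B)[A,A+B],\qquad F(s+t,s)=\sum_{\mathcal P}c(A,B)[A+B,A].
\]
The left side of \eqref{eq:six-term} therefore equals $\sum_{\mathcal P}e(A,B)[A,B]$, where
\[
e(A,B)=c(A,A+B)-2c(A,B)-2\sigma c(B,A)+
\begin{cases}c(A,B-A)&\text{if }B-A\in\N_0^2,\\ \sigma c(B,A-B)&\text{if }A-B\in\N_0^2,\\ 0&\text{on the roots.}\end{cases}
\]
In the first case $e(A,B)=0$, by \eqref{eq:R3} applied to $(A,B-A)$. By \eqref{eq:R2} we have $e(B,A)=\sigma e(A,B)$, so $e$ vanishes in the second case too. On the roots, $e(e_1,e_2)=1$ and $e(e_2,e_1)=\sigma$.
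\end{proof}

\subsection{Definition of the auxiliary functions}
For $B=(j,b)$ with coprime $j,b\geq1$, put
\begin{equation}\label{eq:vartheta}
\vartheta_B=\frac{\lambda(L)}{\lambda(B)}=\frac ab+\frac{\alpha}{b(\alpha j+b)}\in(0,1).
\end{equation}
In $F^\sigma(\tau,1)$ we use the formula $(1+x)^{-d}=\Gamma(d)^{-1}\int_0^\infty t^{d-1}e^{-t(1+x)}dt$ with $x=\tau\lambda(A)/\lambda(B)$. By \eqref{eq:progressions}, the sum over $A$ then consists of two geometric series. We find that $F^\sigma(|\tau|,1)=g^\sigma(\tau)$ for $\tau\neq0$, where
\begin{equation}\label{eq:def-g}
g^\sigma(\tau)=\frac1{\Gamma(d)}\int_0^\infty t^{d-1}e^{-t}\,G^\sigma(t\tau)\,dt,\qquad
G^\sigma(x)=\sum_B\frac{\kappa^\sigma(B)}{\lambda(B)^d}\,K^\sigma_{\vartheta_B}(x),
\end{equation}
and
\[
K^+_\vartheta(x)=\frac{\cosh((\frac12-\vartheta)x)}{\cosh(x/2)},\qquad K^-_\vartheta(x)=\frac{\sinh((\frac12-\vartheta)x)}{\sinh(x/2)}.
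\]
We have $|K^\sigma_\vartheta(x)|\leq2e^{-\min(\vartheta,1-\vartheta)|x|}$ and $\min(\vartheta_B,1-\vartheta_B)\gg|B|^{-1}$. The term of $G^\sigma$ with index $B$ is thus $O(|B|^{4-d}(1+|x|)^{-2})$, which is summable because $d>6$. Hence \eqref{eq:def-g} defines even continuous functions $g^\sigma$ on all of $\R$, of size $O((1+|\tau|)^{-2})$. We set
\[
g_1=\tfrac12(g^++g^-),\qquad g_2=\tfrac12(g^+-g^-).
\]

Since $F^\sigma$ is homogeneous of degree $-d$, Proposition \ref{prop:six-term} with $(s,t)=(\tau,1)$ reads
\[
-Dg^\sigma(\tau)-\sigma\tau^{-d}(Dg^\sigma)(1/\tau)=(\alpha\tau+1)^{-d}+\sigma(\tau+\alpha)^{-d}.
\]
By continuity this holds for all $\tau>0$, including $\tau=1$. Averaging over $\sigma$ gives \eqref{eq:functional}.

Next, $g^+(0)=\sum_B\kappa^+(B)\lambda(B)^{-d}$. Grouping the pairs in $F^+(1,1)$ by their sum and using \eqref{eq:recursion}, we get
\[
g^+(1)=\sum_B\frac{c^+(L,L')+c^+(L',L)}{\lambda(B)^d}=\sum_B\frac{\kappa^+(B)-1}{\lambda(B)^d}.
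\]
Therefore $h_1(0)+h_2(0)=2g^+(0)-2g^+(1)=2\sum_B\lambda(B)^{-d}$, which is \eqref{eq:value}.

\subsection{Positivity of the Fourier transforms}
By \eqref{eq:def-g}, it remains to show that $G^+\pm G^-$ have strictly positive Fourier transforms. Fix $\xi\in\R$ and put $X=\cosh(2\pi^2\xi)\geq1$. By \cite[3.981]{GR} we have $\widehat{K^\sigma_\vartheta}(\xi)=2\pi k^\sigma(\vartheta)/(1+X)$, where
\[
k^+(\vartheta)=\frac{(1+X)X\sin\pi\vartheta}{X^2-\cos^2\pi\vartheta},\qquad
k^-(\vartheta)=\frac{(1+X)\cos\pi\vartheta\,\sin\pi\vartheta}{X^2-\cos^2\pi\vartheta}.
\]
So the following proposition completes the proof of Theorem \ref{thm:auxiliary}.

\begin{proposition}\label{prop:positivity}
For $d\geq8$, $0<\alpha\leq1$, $X\geq1$ and either choice of sign,
\begin{equation}\label{eq:positivity}
\sum_{B=(j,b)}(\alpha j+b)^{-d}\big(\kappa^+(j,b)\,k^+(\vartheta_B)\pm jb\,k^-(\vartheta_B)\big)>0 .
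\end{equation}
\end{proposition}

We first record some bounds that are uniform in $X$. We have
\begin{equation}\label{eq:k-lower}
k^+(\vartheta)\pm k^-(\vartheta)=\frac{(1+X)\sin\pi\vartheta}{X\mp\cos\pi\vartheta}\geq\sin\pi\vartheta ,
\end{equation}
and
\begin{equation}\label{eq:k-upper}
0<k^+(\vartheta)\leq\frac2{\sin\pi\vartheta},\qquad|k^-(\vartheta)|\leq2|\cot\pi\vartheta|,\qquad|(k^\sigma)'(\vartheta)|\leq\frac{2\pi}{\sin^2\pi\vartheta}.
\end{equation}
The first two upper bounds follow from $X^2-\cos^2\pi\vartheta\geq X^2\sin^2\pi\vartheta$. For the third, differentiate the identity in \eqref{eq:k-lower} and use $|X\cos\pi\vartheta\mp1|\leq X\mp\cos\pi\vartheta$. This gives $|(k^+\pm k^-)'|\leq2\pi/(1\mp\cos\pi\vartheta)$, and we average the two bounds.

\begin{proof}[Proof of Proposition \ref{prop:positivity}]
We show that the terms with $b=1$ dominate. For these, $\vartheta_B=\alpha/(1+\alpha j)\leq1/2$ and $\kappa^+(j,1)=j$. By \eqref{eq:k-lower} and $\sin\pi\vartheta_B\geq2\vartheta_B$, their sum is at least $2V$, where
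\[
V=\sum_{n\geq1}\alpha n(1+\alpha n)^{-d-1}.
\]
Comparison with an integral gives $(1+\alpha n)^{-d}\leq d\sum_{n'\geq n}\alpha(1+\alpha n')^{-d-1}$. Hence
\begin{equation}\label{eq:V}
\sup_{n\geq1}\,n(1+\alpha n)^{-d}\leq dV,\qquad\sum_{n\geq1}(1+\alpha n)^{-d}\leq dV .
\end{equation}

Now fix $b\geq2$ and put $\rho=2/(b+1)$. Given $j$, let $n=\lceil j/b\rceil$. Each $n\geq1$ comes from exactly one $j$ in each residue class modulo $b$. From $b(n-1)+1\leq j\leq bn$ and $\alpha\leq1$, we get
\begin{equation}\label{eq:compare}
\frac1{\alpha j+b}\leq\frac\rho{1+\alpha n},\qquad\frac j{\alpha j+b}\leq\frac n{1+\alpha n}.
\end{equation}
Let $a^*=\min(a,b-a)$. By \eqref{eq:vartheta}, $0<\vartheta_B-a/b\leq1/(b(b+1))$. Every $\vartheta\in[a/b,\vartheta_B]$ thus has distance at least $a^*/(b+1)$ from $0$ and from $1$. By concavity of the sine,
\begin{equation}\label{eq:sine}
\sin\pi\vartheta\geq\frac{2a^*}{b+1},\qquad\sin\pi\vartheta\geq\sin\frac\pi{b+1}\geq\frac{3\sqrt3}{2(b+1)}.
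\end{equation}
For $b\geq3$, summation over the $a\in(0,b)$ coprime to $b$ gives
\begin{equation}\label{eq:harmonic}
\sum_a\frac1{a^*}\leq2\sum_{1\leq a\leq(b-1)/2}\frac1a\leq\frac{b+1}2 .
\end{equation}
Put $H_a=b^{-1}\psi(a,b)k^+\pm b\,k^-$. By Lemma \ref{lem:kappa}, the terms of \eqref{eq:positivity} with the given $b$ add up to $E_1(b)+E_2(b)+E_3(b)$, where, with $j\geq1$ coprime to $b$,
\begin{align*}
E_1(b)&=\sum_j(\alpha j+b)^{-d}Z(j,b)\,k^+(\vartheta_B),\\
E_2(b)&=\sum_jj(\alpha j+b)^{-d}\big(H_a(\vartheta_B)-H_a(a/b)\big),\\
E_3(b)&=\sum_jj(\alpha j+b)^{-d}H_a(a/b).
\end{align*}
In each of the next three estimates, the last step uses that $\rho^d$ and $d\rho^d$ decrease in $d$ for $d\geq8$.

\emph{The first sum.} For $b\leq6$ we have $E_1(b)\geq0$ by Lemma \ref{lem:kappa}. For $b\geq7$ we use $|Z|\leq2b$ and $k^+(\vartheta_B)\leq(b+1)/a^*$. By \eqref{eq:V}, \eqref{eq:compare} and \eqref{eq:harmonic},
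\[
|E_1(b)|\leq\rho^d\,dV\cdot b(b+1)^2\leq2V\cdot\frac{1024\,b}{(b+1)^6}.
\]

\emph{The second sum.} By \eqref{eq:vartheta}, \eqref{eq:k-upper} and \eqref{eq:sine},
\[
|H_a(\vartheta_B)-H_a(a/b)|\leq\frac{\alpha}{\alpha j+b}\,(1+b^{-2})\,\frac{8\pi}{27}(b+1)^2 .
\]
By \eqref{eq:compare}, the sum of $\alpha j(\alpha j+b)^{-d-1}$ over one residue class is at most $\rho^dV$. There are at most $b-1$ classes, and $(b-1)(1+b^{-2})\leq b-\frac34$. Therefore
\[
|E_2(b)|\leq\rho^dV\cdot\frac{8\pi}{27}\Big(b-\frac34\Big)(b+1)^2\leq2V\cdot\frac{120\,(b-\frac34)}{(b+1)^6}.
\]

\emph{The third sum.} Here we need cancellation. Define $\chi(j)=H_a(a/b)$ for $j$ coprime to $b$ and $\chi(j)=0$ otherwise. This function has period $b$. Replacing $j$ by $-j$ modulo $b$ replaces $a$ by $b-a$, and
\[
\psi(b-a,b)=-\psi(a,b),\qquad k^+(1-\vartheta)=k^+(\vartheta),\qquad k^-(1-\vartheta)=-k^-(\vartheta).
\]
So $\chi$ is odd. In particular it has mean zero, and $E_3(2)=0$.

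Let $b\geq3$. By \eqref{eq:k-upper}, $|\chi(j)|\leq(1+2b^2/\pi)/a^*$. Since $\chi$ has mean zero, its sum over any interval is bounded in absolute value by half the sum of $|\chi|$ over a period. By \eqref{eq:harmonic}, this is at most $(1+2b^2/\pi)(b+1)/4$. The superlevel sets of the positive sequence $j(\alpha j+b)^{-d}$ are finite intervals, and its maximum is at most $\rho^{d-1}dV$ by \eqref{eq:V} and \eqref{eq:compare}. Writing the sequence as the integral of the indicator functions of these intervals, we obtain
\[
|E_3(b)|\leq\rho^{d-1}dV\cdot\Big(1+\frac{2b^2}\pi\Big)\frac{b+1}4\leq2V\cdot\frac{128\,(1+2b^2/\pi)}{(b+1)^6}.
\]

\emph{Summation over $b$.} By convexity,
\[
\sum_{b\geq7}\frac{1024\,b}{(b+1)^6}\leq1024\int_{15/2}^\infty t^{-5}dt<0.09 .
\]
For the other two sums, let $\zeta_q(s)=\sum_{n\geq q}n^{-s}$. The values of $\zeta(4)$, $\zeta(5)$ and $\zeta(6)$ give, each to within $10^{-6}$,
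\begin{gather*}
\zeta_3(5)\approx0.005678,\qquad\zeta_3(6)\approx0.001718,\\
\zeta_4(4)\approx0.007478,\qquad\zeta_4(5)\approx0.001563,\qquad\zeta_4(6)\approx0.000346 .
\end{gather*}
Hence
\begin{align*}
\sum_{b\geq2}\frac{120\,(b-\frac34)}{(b+1)^6}&=120\Big(\zeta_3(5)-\frac74\zeta_3(6)\Big)<0.33,\\
\sum_{b\geq3}\frac{128\,(1+2b^2/\pi)}{(b+1)^6}&=128\,\zeta_4(6)+\frac{256}\pi\big(\zeta_4(4)-2\zeta_4(5)+\zeta_4(6)\big)<0.43 .
\end{align*}
The left side of \eqref{eq:positivity} is therefore at least $2V(1-0.09-0.33-0.43)>0$.
\end{proof}

\section{Uniqueness among lattices and roots of optimal functions}\label{sec:complements}
\subsection{Lattices that attain the bound}
We use two results on lattice points in dimension $d\geq5$. Call a lattice \emph{rational} if its Gram matrix is a real multiple of an integer matrix. G\"otze \cite{Gotze} proved that $\Delta(r)=o(r^{d-2})$ for lattices that are not rational. Landau \cite{Landau} proved that for a coset of a finite index sublattice of a rational lattice, the number of points in $B_r$ equals the volume term up to $O(r^{d-2})$.

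\begin{proposition}\label{prop:lattices}
Let $d\geq8$ and let $\Lambda\subset\R^d$ be a lattice of covolume one. If $S_d$ is a spectrum of its counting measure, then $\Lambda$ is even unimodular.
\end{proposition}
\begin{proof}
The limit in \eqref{eq:variance-limit} is positive for $S=S_d$. So $\Delta(r)$ is not $o(r^{d-2})$, and $\Lambda$ is rational. The numbers $|x|^2/2$ with $x\in\Lambda$ thus generate a group $q^{-1}\Z$ with real $q>0$. Then $\theta_\mu$, and hence $S_d$, has period $q$, so that $q$ is an integer. It follows that $|x|^2/2$ is constant modulo $1$ on each coset of $q\Lambda$.

Suppose that $|x_0|^2/2\notin\Z$ for some $x_0\in\Lambda$. By Landau's theorem there is a $T>0$ such that, for all large $s$, each of $q\Lambda$ and $x_0+q\Lambda$ contains $\gg s^{d/2-1}$ points with $s\leq|x|^2/2<s+T$. Let $h=D\varphi$ with $\varphi(\tau)=e^{-\pi\tau^2}$, so that $\hat h\geq0$. In \eqref{eq:pairs}, keep only the pairs $x\in q\Lambda$, $x'\in x_0+q\Lambda$ that lie in the same such shell, with $s\in T\N$. On these pairs $\hat h$ is bounded below. Hence $\int h(\tau)|\theta_\mu(\tau+iy)|^2d\tau\gg y^{1-d}$ for small $y$, and so $\int h\,dS_d>0$. But this integral vanishes, because $S_d$ has period $1$. Thus $\Lambda$ is even, and it is unimodular since its covolume is one.
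\end{proof}

\subsection{Optimal functions in the Cohn--Elkies bound}
Let $U\subset\R^d$ be an open ball centered at the origin. The Cohn--Elkies problem \cite{CE} is to maximize $\hat f(0)$ over the continuous integrable real functions $f$ with $f(0)=1$, with $f\leq0$ outside $U$ and with $\hat f\geq0$. Choose the radius of $U$ so that the supremum is $1$. Kolountzakis, Lev and Matolcsi \cite{KLM} proved that there is no duality gap, and that both this problem and its dual have extremizers. In our terms, there is an optimal $f$, which may be taken radial, and there is a positive pair $(\mu,\nu)$ with $\mu(U\setminus\{0\})=0$.

Numerical work \cite{ACHLT} suggests that in high dimensions the squared root radii of $f$ are eventually spaced about $2$ apart. For the related sign uncertainty principle, extremizers are known to have infinitely many roots \cite{GOS}. Our bound gives nearly the predicted number of roots.

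\begin{corollary}
Let $d\geq8$ and let $f$ be a radial optimal function, normalized as above. Then the number $N(R)$ of radii $r\leq R$ at which $f$ vanishes satisfies \eqref{eq:count}. The same holds for $\hat f$.
\end{corollary}
\begin{proof}
Let $\varphi_\eta$ be a smooth even approximate identity supported in $B_\eta$, with $\varphi_\eta\geq0$ and $\widehat{\varphi_\eta}\geq0$. The summation formula for the translates of $\varphi_\eta$, integrated against $f$, gives $\int\hat f\,\widehat{\varphi_\eta}\,d\nu=\int f*\varphi_\eta\,d\mu$. As $\eta\to0$, the functions $f*\varphi_\eta$ converge locally uniformly to $f$, and they are nonpositive outside a fixed ball. Fatou's lemma, applied on both sides, yields
\[
1\leq\int\hat f\,d\nu\leq\int f\,d\mu\leq1 .
\]
Hence, away from the origin, $f$ vanishes on the support of $\mu$ and $\hat f$ vanishes on the support of $\nu$. Now apply Corollary \ref{cor:spheres} to $(\mu,\nu)$ and to $(\nu,\mu)$.
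\end{proof}

\begin{thebibliography}{99}
\bibitem{ACHLT} N. Afkhami-Jeddi, H. Cohn, T. Hartman, D. de Laat and A. Tajdini. \emph{High-dimensional sphere packing and the modular bootstrap.} J. High Energy Phys., (12):066, 2020.
\bibitem{CCV} A. Cohen, H. Cohn and M. Viazovska. \emph{The stealthiest particle configurations in 8 and 24 dimensions.} arXiv:2609.03121, 2026.
\bibitem{CE} H. Cohn and N. Elkies. \emph{New upper bounds on sphere packings I.} Ann. of Math., 157:689--714, 2003.
\bibitem{CK} H. Cohn and A. Kumar. \emph{Universally optimal distribution of points on spheres.} J. Amer. Math. Soc., 20:99--148, 2007.
\bibitem{CKMRV17} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska. \emph{The sphere packing problem in dimension 24.} Ann. of Math., 185:1017--1033, 2017.
\bibitem{CKMRV22} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska. \emph{Universal optimality of the $E_8$ and Leech lattices and interpolation formulas.} Ann. of Math., 196:983--1082, 2022.
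\bibitem{CS} J. H. Conway and N. J. A. Sloane. \emph{Lattices with few distances.} J. Number Theory, 39:75--90, 1991.
\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes. \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture.} Ann. of Math., 147:93--141, 1998.
\bibitem{GOS} F. Gon\c calves, D. Oliveira e Silva and S. Steinerberger. \emph{Hermite polynomials, linear flows on the torus, and an uncertainty principle for roots.} J. Math. Anal. Appl., 451:678--711, 2017.
\bibitem{Gotze} F. G\"otze. \emph{Lattice point problems and values of quadratic forms.} Invent. Math., 157:195--226, 2004.
\bibitem{GR} I. S. Gradshteyn and I. M. Ryzhik. \emph{Table of Integrals, Series, and Products.} Elsevier/Academic Press, 2007.
\bibitem{GK} L. Guth and N. H. Katz. \emph{On the Erd\H os distinct distances problem in the plane.} Ann. of Math., 181:155--190, 2015.
\bibitem{KLM} M. N. Kolountzakis, N. Lev and M. Matolcsi. \emph{The Tur\'an and Delsarte problems and their duals.} arXiv:2510.10172, 2025.
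\bibitem{Landau} E. Landau. \emph{\"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden.} Math. Z., 21:126--132, 1924.
\bibitem{LZ} J. Lewis and D. Zagier. \emph{Period functions for Maass wave forms. I.} Ann. of Math., 153:191--258, 2001.
\bibitem{Mattila} P. Mattila. \emph{Spherical averages of Fourier transforms of measures with finite energy; dimensions of intersections and distance sets.} Mathematika, 34:207--228, 1987.
\bibitem{Mon73} H. L. Montgomery. \emph{The pair correlation of zeros of the zeta function.} Proc. Sympos. Pure Math., 24:181--193, 1973.
\bibitem{Mon94} H. L. Montgomery. \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis.} American Mathematical Society, 1994.
\bibitem{OAI-Erdos} OpenAI. \emph{The higher-dimensional Erd\H os distinct-distances conjecture.} Preprint, github.com/openai/math, 2026.
\bibitem{OAI-triangular} OpenAI. \emph{Universal optimality of the triangular lattice.} Preprint, github.com/openai/math, 2026.
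\bibitem{RV} D. Radchenko and M. Viazovska. \emph{Fourier interpolation on the real line.} Publ. Math. IH\'ES, 129:51--81, 2019.
\bibitem{Rankin} R. A. Rankin. \emph{Contributions to the theory of Ramanujan's function $\tau(n)$ and similar arithmetical functions. II.} Proc. Cambridge Philos. Soc., 35:357--372, 1939.
\bibitem{Stoller} M. Stoller. \emph{Fourier interpolation from spheres.} Trans. Amer. Math. Soc., 374:8045--8079, 2021.
\bibitem{TYZ} J. Tidor, H.-H. H. Yu and D. Zakharov. \emph{The Erd\H os distinct distances problem in $\R^3$.} arXiv:2608.14454, 2026.
\bibitem{Viazovska} M. Viazovska. \emph{The sphere packing problem in dimension 8.} Ann. of Math., 185:991--1015, 2017.
\end{thebibliography}

\end{document}
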